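\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{teoalpha}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\N}{N}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\Aone}{{\mathbb A^1}}

\title{Zero-cycles on abelian varieties with potentially toric reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of Colliot-Th\'el\`ene predicts that the Albanese kernel of a smooth projective variety over a $p$-adic field is the direct sum of a finite group and a divisible group. We prove this for every torsor under an abelian variety with potentially toric reduction. There is no restriction on $p$, on the dimension, or on the wild ramification. We deduce the same statement for Somekawa $K$-groups of such abelian varieties, and for products of pointed curves whose Jacobians have potentially toric reduction. This removes the splitting hypothesis from the toric case of a theorem of Raskind and Spiess. The proof uses no integral model.
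\end{abstract}

\maketitle

\section*{Introduction}

The Albanese map is the basic invariant of a zero-cycle of degree zero. On a curve it is injective. In higher dimension its kernel depends strongly on the ground field: it can be enormous over the complex numbers, while over a finite field it is finite. Over a $p$-adic field one expects both phenomena to occur and to separate cleanly. We first recall this expectation and what is known about it, and then state our results.

\smallskip

Let $k$ be a finite extension of $\mathbb Q_p$, and let $X$ be a smooth projective geometrically connected variety over $k$. Write $A_0(X)\subseteq \CH_0(X)$ for the classes of degree zero, and
\[
F^2(X)=\ker\bigl(A_0(X)\to \Alb_X(k)\bigr)
\]
for the \emph{Albanese kernel}. Colliot-Th\'el\`ene \cite{CT95} conjectured that $F^2(X)$ is the direct sum of a finite group and a divisible group; see also \cite{RS}. In particular $\CH_0(X)/m$ should be finite for every $m\ge1$.

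For $m$ prime to $p$, this finiteness follows from the work of Saito and Sato \cite{SS} and from Gabber's alterations of degree prime to $\ell$; see \cite{CT11}. At the prime $p$, Raskind and Spiess \cite{RS} treated products of curves whose Jacobians have a mixture of good ordinary and split multiplicative reduction, and Yamazaki \cite{Yam} refined this for products of Mumford curves. Gazaki and Leal \cite{GL} allowed one supersingular factor in a product of elliptic curves over an unramified field. For abelian varieties, Gazaki \cite{Gaz} related a filtration of $\CH_0$ to Somekawa $K$-groups.

The results at $p$ just quoted impose a condition on the reduction over $k$ itself. Suppose that the condition holds only over an extension $k'$. A norm argument still bounds the exponent of $F^2(X)$ modulo its maximal divisible subgroup, but it gives no finiteness when $p$ divides $[k':k]$. Our main result carries out this descent for toric reduction.

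\begin{teoalpha}\label{T:main}
Let $A$ be an abelian variety over $k$ with potentially toric reduction, and let $X$ be a torsor under $A$. Then $\CH_0(X)/m$ is finite for every $m\geq 1$, and $F^2(X)$ is the direct sum of a finite group and a divisible group.
\end{teoalpha}

Theorem~\ref{T:main} is proven in \S\ref{S:proof}. Its hypothesis is geometric, and the ramification can be arbitrarily wild: one may take $A=E\otimes_{\mathbb Z} M$ for a Tate curve $E$ and any Galois lattice $M$. We do not settle the conjecture in general. In particular, we prove nothing for abelian varieties whose potential reduction has a nonzero abelian part.

\smallskip

Let $K(k;A_1,\dots,A_r)$ denote the $K$-group of Somekawa \cite{Som}. The following consequence is also proven in \S\ref{S:proof}.

\begin{teoalpha}\label{T:som}
\begin{enumerate}[label=(\roman*)]
\item Let $r\geq2$, and let $A_1,\dots,A_r$ be abelian varieties over $k$ with potentially toric reduction. Then $K(k;A_1,\dots,A_r)$ is the direct sum of a finite group and a divisible group.
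\item Colliot-Th\'el\`ene's conjecture holds for every product of smooth projective curves over $k$ that have rational points and whose Jacobians have potentially toric reduction.
\end{enumerate}
\end{teoalpha}

For split toric reduction, Theorem~\ref{T:som} goes back to \cite{RS}. Our proof does not rely on the injectivity of a Galois symbol, which can fail over $p$-adic fields \cite{NonInj}.

\smallskip

Yamazaki \cite{Yam} used rigid uniformization to compare Somekawa $K$-groups with Milnor $K$-groups. We need a comparison of this kind for zero-cycles themselves. Write $H_0^S$ for Suslin homology in degree zero.

\begin{teoalpha}\label{T:an}
Let $V$ be a smooth variety and $X$ a smooth projective variety over $k$. For every $m\ge1$, a rigid analytic map $V^\an\to X^\an$ induces a homomorphism $H_0^S(V)/m\to\CH_0(X)/m$.
\end{teoalpha}

Theorem~\ref{T:an} is proven in \S\ref{S:an}, and it gives the split case of Theorem~\ref{T:main} in \S\ref{S:unif}. The substance of the paper is the descent from a splitting field $k'$. We work modulo norms from the subfields of $k'$ other than $k$, so that only points over fields linearly disjoint from $k'$ matter. Each such field contributes finitely many classes (\S\ref{S:norms}), but there are infinitely many fields. In \S\ref{S:move} we show that one field of each degree $p^j$ suffices. In \S\ref{S:curve} we choose almost all of these fields to be residue fields of a single curve, and conclude by Mattuck's theorem.

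The idea of comparing zero-cycles by joining their residue fields in a pencil is used by Chernousov and Merkurjev \cite{CM} and by Krashen \cite{Kra} for homogeneous varieties. Here the pencil must be defined over $k$, and it must split a Brauer class after extension to $k'$. We obtain it from the norm limitation theorem, applied to a wreath product (Lemma~\ref{L:step}).

\subsection*{Notation and Conventions}
The field $k$ is always a finite extension of $\mathbb Q_p$. Curves over $k$ need not be geometrically connected. For an abelian group $M$ we put $M/m=M/mM$. An analytic map $\varphi$ acts on zero-cycles by $\varphi_*[x]=[k(x):k(\varphi(x))]\,[\varphi(x)]$. An abelian variety has \emph{potentially toric reduction} if, over some finite extension, the identity component of the special fiber of its N\'eron model is a torus.

We use Mattuck's theorem \cite{Mat}: for an abelian variety $J$ over $k$, the group $J(k)$ has a subgroup of finite index isomorphic to $\OO_k^{\dim J}$. Hence $J(k)_{\mathrm{tors}}$ and $J(k)/m$ are finite. Our reference for local class field theory is \cite{Ser}.

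\section{Zero-cycles and analytic maps}\label{S:an}

Fix $m\ge1$, and let $\DD\subset (\Aone)^\an$ be the closed disc about $0$ of radius $\rho=|mp^2|^{-1}$.

\subsection{Two lemmas on discs}

\begin{lem}\label{L:disc}
Let $J$ be an abelian variety over $k$, and let $\phi:\DD\to J^\an$ be an analytic map with $\phi(0)=0$. Then $\phi(1)\in mJ(k)$.
\end{lem}

\begin{proof}
Pulling back $[m]:J\to J$ gives a $J[m]$-torsor over $\DD$ with a $k$-point above $0$. Choose a finite Galois extension $k_1/k$ over which $J[m]$ is a power of $\mu_m$. The ring $\OO(\DD_{k_1})$ is principal, so over $k_1$ the torsor is obtained by extracting $m$-th roots of finitely many units $f$. We may normalize them by $f(0)=1$.

A unit $f=1+\sum_{i\ge1} a_iz^i$ satisfies $|a_i|\rho^i<1$. Thus $|f-1|<|mp^2|$ on the closed unit disc, and $\exp(m^{-1}\log f)$ converges there. The torsor therefore splits over the unit disc after extension to $k_1$. Its unique section through the given $k$-point is Galois invariant, hence defined over $k$. Evaluate this section at $1$.
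\end{proof}

We use the following form of Elkik's approximation theorem \cite{Elk}; see also \cite[Prop.~5.4.21]{GR}. Let $R$ be a $p$-torsion-free Noetherian ring, henselian along $pR$, with $p$-adic completion $\widehat R$. Then a smooth affine $R[1/p]$-scheme that has a point over $\widehat R[1/p]$ has a point over $R[1/p]$.

\begin{lem}\label{L:approx}
Let $W\to\Aone$ be smooth and affine, and let $w\in W(\OO(\DD))$ be a section over $\DD$. There exist a connected curve $B$ \'etale over $\Aone$, an analytic section $s:\DD\to B^\an$, and an $\Aone$-morphism $w':B\to W$, such that $w'(s(i))=w(i)$ for $i=0,1$.
\end{lem}

\begin{proof}
Let $W^*$ be the dilatation of $W$ at the $k$-points $w(0)$ and $w(1)$ of the fibers over $0$ and $1$ \cite[\S3.2]{BLR}. It is smooth and affine over $\Aone$. Its points in a flat $k[z]$-algebra are the points of $W$ that reduce to $w(i)$ modulo $z-i$ for $i=0,1$. In particular $w\in W^*(\OO(\DD))$.

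Let $R$ be the henselization of $\OO_k[mp^2z]$ along $p$. Then $\widehat R[1/p]=\OO(\DD)$, so $W^*$ has a point over $R[1/p]$. This ring is a filtered colimit of \'etale $k[z]$-algebras, and the point is defined over one of them, say $\OO(B)$. The map $\OO(B)\to\OO(\DD)$ gives $s$. Replace $B$ by the component containing $s(\DD)$.
\end{proof}

\subsection{Reciprocity along analytic curves}

\begin{pro}\label{P:recip}
Let $X$ be a smooth projective variety and $C$ a connected smooth projective curve over $k$. Let $S\subset C$ be a finite set of closed points, and let $g:(C\smallsetminus S)^\an\to X^\an$ be an analytic map. If $h\in k(C)^\times$ takes the value $1$ at every point of $S$, then
\[
g_*\dv(h)\in m\CH_0(X).
\]
\end{pro}

\begin{proof}
We may assume that $h$ is not algebraic over $k$. Put $z=h/(h-1)$ and $C^\circ=C\smallsetminus h^{-1}(1)$. Then $z:C^\circ\to\Aone$ is finite and flat, and $\dv(h)=z^*[0]-z^*[1]$.

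The preimage $U$ of $\DD$ is affinoid, with $\OO(U)=\OO(C^\circ)\otimes_{k[z]}\OO(\DD)$. As $X$ is projective, $g|_U$ is given by a morphism of schemes $\Spec\OO(U)\to X$. By Jouanolou's lemma \cite{Jou} there is a torsor $\widetilde X\to X$ under a vector bundle with $\widetilde X$ affine, and our morphism lifts to $\widetilde X$. Let $W$ be the Weil restriction of $\widetilde X\times C^\circ$ along $z$. It is smooth and affine over $\Aone$ \cite[\S7.6]{BLR}, and the lift is a section $w\in W(\OO(\DD))$.

Take $B$, $s$ and $w'$ as in Lemma~\ref{L:approx}. The curve $Z=B\times_{\Aone}C^\circ$ is smooth, and it is finite and flat over $B$. The map $w'$ gives a morphism $Z\to X$ that agrees with $g$ on the fibers over $s(0)$ and $s(1)$. Passing to smooth compactifications, pull-back and push-forward define a homomorphism
\[
\gamma:\Pic(\overline B)\to\Pic(\overline Z)\to\CH_0(X),\qquad \gamma([s(i)])=g_*z^*[i]\quad(i=0,1).
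\]
The curve $\overline B$ has the $k$-point $s(0)$, so it is geometrically connected and $\Pic^0(\overline B)=J(k)$ for its Jacobian $J$. Lemma~\ref{L:disc}, applied to $a\mapsto[s(a)]-[s(0)]$, gives $[s(0)]-[s(1)]\in m\Pic(\overline B)$. Now apply $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:an}]
By definition, $H_0^S(V)$ is the group of zero-cycles on $V$ modulo the differences $Z_0-Z_1$, where $Z\subset\Aone\times V$ is integral, finite and surjective over $\Aone$. Apply Proposition~\ref{P:recip} to the normalization of $Z$ and to $h=z/(z-1)$, with $S$ the set of points over $z=\infty$.
\end{proof}

\section{Uniformization}\label{S:unif}

Let $A$ and $X$ be as in Theorem~\ref{T:main}. A \emph{splitting field} will mean a finite Galois extension $k'/k$ such that $A_{k'}$ has split toric reduction, $X(k')\neq\emptyset$, and $\mu_p\subset k'$. Fix one, and put $\Gamma=\Gal(k'/k)$ and $n=|\Gamma|$. For a $k$-algebra $R$ we write $R'=R\otimes_kk'$.

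\begin{dfn}
A finite extension $L/k$ is \emph{disjoint} if $L'$ is a field. Equivalently, $L$ contains no copy of a field $k''$ with $k\subsetneq k''\subseteq k'$.
\end{dfn}

\subsection{Lifting points to torsors under a torus}

By the uniformization theorem \cite{BL}, we have $A_{k'}^\an=(\mathbb G_m^g)^\an/\Lambda$ for a lattice $\Lambda\subset\mathbb G_m^g(k')$. Isomorphisms between such quotients lift uniquely to isomorphisms of algebraic tori. The descent datum of $A$ therefore defines a $k$-torus $T$, split by $k'$, together with an analytic homomorphism $T^\an\to A^\an$. For disjoint $L$ we have $A(L')=T(L')/\Lambda$ as $\Gamma$-modules.

\begin{lem}\label{L:lift}
There are finitely many $T$-torsors $P_i$ over $k$, split by $k'$, and analytic maps $\varphi_i:P_i^\an\to X^\an$, such that $X(L)=\bigcup_i\varphi_i(P_i(L))$ for every disjoint field $L$.
\end{lem}

\begin{proof}
Write $X$ as the twist of $A$ by a cocycle $(a_\sigma)\in Z^1(\Gamma,A(k'))$. A cocycle $(t_\sigma)\in Z^1(\Gamma,T(k'))$ lifting $(a_\sigma)$ defines a torsor $P$ and, by Galois descent, a map $P^\an\to X^\an$. Two such lifts differ by an element of $Z^1(\Gamma,\Lambda)$. As $H^1(\Gamma,\Lambda)$ is finite, there are finitely many lifts up to coboundaries of elements of $\Lambda$. Choose representatives.

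A point of $X(L)$ is a point $x\in A(L')$ with $a_\sigma+\sigma x=x$ for all $\sigma$. Lift it to $\tilde x\in T(L')$ and put $t_\sigma=\tilde x/\sigma\tilde x$. This cocycle lifts $(a_\sigma)$, so it has values in $T(k')$. After multiplying $\tilde x$ by an element of $\Lambda$, it is one of our representatives. Then $\tilde x$ is an $L$-point of the corresponding torsor.
\end{proof}

\subsection{The split case}

\begin{pro}\label{P:split}
Suppose that $k'=k$. Then $\CH_0(X)/m$ is finite for all $m\ge1$. Moreover $\nu F^2(X)$ is divisible, where $\nu$ is the number of roots of unity in $k$.
\end{pro}

\begin{proof}
Here $X=A$ and $T=\mathbb G_m^g$. Since $T(L)\to A(L)$ is onto for every finite $L/k$, every zero-cycle on $X$ lifts to $T$. Theorem~\ref{T:an} thus gives surjections $H_0^S(T)/m\to\CH_0(X)/m$. By \cite[Thm.~5.1]{MVW},
\[
H_0^S(T)=\bigoplus_{I\subseteq\{1,\dots,g\}}K^M_{|I|}(k)=\mathbb Z\oplus T(k)\oplus H,
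\]
where $H$ collects the terms with $|I|\ge2$. The group $K_2^M(k)$ is the direct sum of a cyclic group of order $\nu$ and a divisible group, and $K_i^M(k)$ is divisible for $i\geq3$ \cite[Ex.~1.7]{Mil}. This proves the first assertion, and shows that $\nu H$ is divisible.

Let $\xi\in F^2(X)$, and lift it to a zero-cycle on $T$. The lift has degree zero, and its component in $T(k)$ is an element $\lambda$ of $\Lambda$. Subtracting $[\lambda]-[1]$, we obtain a lift whose class lies in $H$. Hence $\nu\xi\in m\CH_0(X)$ for all $m$.

Let $c$ be the order of $A(k)_{\mathrm{tors}}$. Given $m$, write $\nu\xi=m\nu c\,\eta$. Then $\eta$ has degree zero and its image in $A(k)$ is torsion, so $c\eta\in F^2(X)$. Thus $\nu\xi\in m\cdot\nu F^2(X)$.
\end{proof}

\section{Zero-cycles modulo norms}\label{S:norms}

In \S\S\ref{S:norms}--\ref{S:curve} we assume that
\begin{equation}\label{E:hyp}
\Gamma\text{ is a nontrivial $p$-group},\qquad [k:\mathbb Q_p]>2n .
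\end{equation}
The first condition forces $\mu_p\subset k$. We put
\[
Q=\CH_0(X)\Big/\Bigl(p\CH_0(X)+\sum_{k\subsetneq k''\subseteq k'}\N_{k''/k}\CH_0(X_{k''})\Bigr),
\]
and our aim is to show that $Q$ is finite.

Fix one of the maps $\varphi:P^\an\to X^\an$ of Lemma~\ref{L:lift}. For a finite extension $L/k$ and $x\in P(L)$, let $\langle x\rangle\in Q$ be the push-forward of the fundamental class along $\varphi(x):\Spec L\to X$. It vanishes if $L$ is not disjoint, and $\langle x_M\rangle=[M:L]\langle x\rangle$ for a finite extension $M/L$. Put
\[
\Sigma(L)=\{\langle x\rangle : x\in P(L)\}\subseteq Q .
\]

\subsection{Fundamental classes}

Let $Y$ be the cocharacter lattice of $T$. For disjoint $L$, let
\[
u_L\in H^2(\Gamma,L'^\times)=\Br(L'/L)
\]
be the class of invariant $1/n$. By the Tate--Nakayama theorem, cup product with $u_L$ gives isomorphisms
\begin{equation}\label{E:TN}
\widehat H^{-1}(\Gamma,Y)\xrightarrow{\ \sim\ }H^1(\Gamma,T(L')),\qquad
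\widehat H^{-2}(\Gamma,Y)\xrightarrow{\ \sim\ }T(L)/\N T(L').
\end{equation}
These groups are finite and killed by $n$. If $M\supseteq L$ is also disjoint, the image of $u_L$ over $M$ is $[M:L]u_M$. Write the class of $P$ as $u_k\cup\lambda$ with $\lambda\in\widehat H^{-1}(\Gamma,Y)$. Then, for disjoint $L$,
\begin{equation}\label{E:points}
P(L)\neq\emptyset\iff [L:k]\,\lambda=0 .
\end{equation}

\subsection{Reciprocity modulo norms}

Let $C$ be a connected smooth projective curve over $k$. We call a closed point of $C$ \emph{split} if it has $n$ preimages in $C_{k'}$, that is, if its residue field contains a copy of $k'$. Modulo norms, poles at split points are harmless.

\begin{lem}\label{L:splitpoles}
Let $S\subset C$ be a finite set of split points, let $g:C\smallsetminus S\to P$ be a morphism, and let $h\in k(C)^\times$ be a unit along $S$. Then $(\varphi g)_*\dv(h)=0$ in $Q$.
\end{lem}

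\begin{proof}
Choose an invertible rational function $h'$ on $C_{k'}$ that has the value $h(s)$ at one preimage of each $s\in S$, and the value $1$ at the other preimages. Then $h/\N h'$ is equal to $1$ on $S$. By Proposition~\ref{P:recip}, the class $(\varphi g)_*\dv(h/\N h')$ lies in $p\CH_0(X)$. On the other hand, $(\varphi g)_*\dv(\N h')$ is the norm of a zero-cycle on $X_{k'}$.
\end{proof}

\begin{lem}\label{L:onefield}
Let $L$ be disjoint.
\begin{enumerate}[label=(\roman*)]
\item For $x\in P(L)$, the class $\langle x\rangle$ depends only on the orbit of $x$ under $\N T(L')$. In particular $\Sigma(L)$ is finite.
\item If $M/L$ has degree $d$ prime to $p$, then $M$ is disjoint and $\Sigma(M)=d\cdot\Sigma(L)$.
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ The group $T(L')$ is generated by the elements $y\otimes a$ with $y\in Y$ and $a\in L'^\times$. Write $a=a_1/a_2$, where each $a_i$ generates $L'$ over $L$. This is possible because $a_2$ has only to avoid finitely many proper $L$-subspaces of $L'$. The rational map
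\[
g(t)=x\cdot\N\Bigl(y\otimes\frac{t-a_1}{t-a_2}\Bigr)
\]
from $\mathbb P^1_L$ to $P$ is regular outside the closed points defined by $a_1$ and $a_2$, which are split. We have $g(0)=x\cdot\N(y\otimes a)$ and $g(\infty)=x$. Apply Lemma~\ref{L:splitpoles} with $h=t$. The finiteness follows from \eqref{E:TN}.

$(ii)$ The field $M$ is disjoint because $d$ is prime to $n$. By \eqref{E:points}, $P(M)$ is nonempty if and only if $P(L)$ is. Under \eqref{E:TN}, the map $T(L)/\N T(L')\to T(M)/\N T(M')$ is multiplication by $d$, so it is bijective. Hence every $\N T(M')$-orbit in $P(M)$ meets $P(L)$, and we conclude by $(i)$.
\end{proof}

\section{Changing the field of a point}\label{S:move}

\subsection{Pencils that split a Brauer class}

\begin{lem}\label{L:pencil}
Let $L_1$ and $L_2$ be disjoint fields of degree $d$ over $k$, and let $\beta\in\Br(k)$ have invariant $1/(nd)$. Suppose that there are a connected smooth projective curve $C$ over $k$ and a function $t\in k(C)^\times$ such that
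\begin{enumerate}[label=(\roman*)]
\item $\dv(t)=[c_1]-[c_2]$, where $c_i$ is a closed point with residue field $L_i$;
\item $\beta$ vanishes in $\Br(k(C)\otimes_kk')$.
\end{enumerate}
Then $\Sigma(L_1)=\Sigma(L_2)$.
\end{lem}

\begin{proof}
The curve $C_{k'}$ is connected, since it has a single point over $c_1$. Let $R\subset k(C)$ be the ring of functions whose poles are all split points.

We claim that $\Pic(C_{k'})$ is generated by points lying over split points. Let $\mathcal L$ be very ample on $C_{k'}$, and regard $H^0(C_{k'},\mathcal L)$ as an affine space over $k$. Consider the sections whose divisor $Z$ satisfies $Z\cap\sigma Z=\emptyset$ for all $\sigma\neq1$ in $\Gamma$. They form a Zariski open subset. It is nonempty, because over $\bar k$ the affine space is the product of the spaces of sections of the $n$ conjugates of $\mathcal L$. It therefore has a $k$-point. Every point of the corresponding divisor has trivial stabilizer in $\Gamma$, and so lies over a split point. Since very ample classes generate $\Pic(C_{k'})$, the claim follows.

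Thus $R'$ is a Dedekind domain with $\Pic(R')=0$. The Hochschild--Serre spectral sequence gives
\[
H^2(\Gamma,R'^\times)=\ker\bigl(\Br(R)\to\Br(R')\bigr).
\]
As $\Br(R')$ injects into the Brauer group of its fraction field, $(ii)$ shows that $\beta$ defines a class $\beta_R\in H^2(\Gamma,R'^\times)$. The points $c_1$ and $c_2$ are not split, so they belong to $\Spec R$. Comparing invariants, we see that $d\beta_R$ is the image of $u_k$, and that $\beta_R$ specializes at $c_1$ to $u_{L_1}$.

Let $x\in P(L_1)$. Then $d\lambda=0$ by \eqref{E:points}, so the class of $P$ in $H^1(\Gamma,T(R'))$ is $d\beta_R\cup\lambda=0$. Hence $P(R)\neq\emptyset$. Moreover, the classes $\beta_R\cup\mu$, for $\mu\in\widehat H^{-2}(\Gamma,Y)$, are represented by elements of $T(R)$, and by \eqref{E:TN} they specialize to all of $T(L_1)/\N T(L_1')$. We can therefore find $g\in P(R)$ such that $g(c_1)$ lies in the $\N T(L_1')$-orbit of $x$.

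The map $g$ is regular outside a finite set of split points. By Lemmas~\ref{L:onefield} and~\ref{L:splitpoles},
\[
\langle x\rangle=\langle g(c_1)\rangle=\langle g(c_2)\rangle\in\Sigma(L_2).
\]
The opposite inclusion follows by symmetry.
\end{proof}

\subsection{Cyclic extensions of degree $p$}

Fix a primitive $p$-th root of unity in $k$, and write $(a,c)$ for the corresponding symbol in the $p$-torsion of the Brauer group.

\begin{lem}\label{L:step}
Let $F/k$ be finite, and let $L_1$ and $L_2$ be cyclic extensions of $F$ of degree $p$. If $L_1$ and $L_2$ are disjoint, then $\Sigma(L_1)=\Sigma(L_2)$.
\end{lem}

\begin{proof}
The field $F$ is disjoint. Let $\beta$ be as in Lemma~\ref{L:pencil}, with $d=p[F:k]$. Its image $\beta_{F'}$ has invariant $1/p$. Write $L_1=F(a^{1/p})$ and $L_2=F(b^{1/p})$.

\emph{Step 1: a common slot.} The Hilbert symbol is a perfect pairing on $V=F^\times/p$, a space of dimension $[F:\mathbb Q_p]+2$. Let $V_0$ be the kernel of $V\to F'^\times/p$. It has at most $n$ elements, and $a,b\notin V_0$ because $L_1$ and $L_2$ are disjoint. We have
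\begin{equation}\label{E:proj}
\inv_{F'}(v,c)=\inv_F(v,\N c)\qquad(v\in F^\times,\ c\in F'^\times),
\end{equation}
so the image of $\N F'^\times$ in $V$ is $V_0^\perp$.

The space $V_0^\perp$ is contained in neither $a^\perp$ nor $b^\perp$, so it has an element lying in neither. We may add to this element any element of $V_0^\perp\cap a^\perp\cap b^\perp$. That subspace has dimension at least $[F:\mathbb Q_p]-\dim V_0$, which exceeds $\dim V_0$ by \eqref{E:hyp}. So we may also arrange that our element is not in $V_0$. We have found $c\in F'^\times$ whose norm $c_0$ satisfies
\[
(a,c_0)\neq0,\qquad (b,c_0)\ne0,\qquad c_0\notin (F'^\times)^p .
\]
Replace $c$, and then $b$, by suitable powers prime to $p$. By \eqref{E:proj} we may then assume that
\begin{equation}\label{E:slot}
(a,c)=\beta_{F'}\ \text{ in }\Br(F'),\qquad (b/a,c_0)=0\ \text{ in }\Br(F).
\end{equation}

\emph{Step 2: a wreath product.} Since $\Gamma$ is a $p$-group, every nonzero left ideal of $\mathbb F_p[\Gamma]$ contains $\sum_\sigma\sigma$. As $c_0$ is not a $p$-th power in $F'$, the class of $c$ generates a free $\mathbb F_p[\Gamma]$-submodule of $F'^\times/p$.

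Let $\widetilde F$ be obtained from $F'$ by adjoining $p$-th roots of all the conjugates of $c$. It is Galois over $F$, and by Kummer theory $\Delta=\Gal(\widetilde F/F')$ is a free $\mathbb F_p[\Gamma]$-module of rank one. Hence $H^2(\Gamma,\Delta)=0$, and $\Gal(\widetilde F/F)\cong\Delta\rtimes\Gamma$. Let $E$ be the fixed field of a complement $\Gamma$, so that $E\otimes_FF'=\widetilde F$.

The maximal abelian subextension of $E/F$ has as its Galois group the group of coinvariants $\Delta_\Gamma$, which has order $p$. The element $\N_{\widetilde F/E}(c^{1/p})$ of $E$ is a $p$-th root of $c_0$. So this subextension is $F(c_0^{1/p})$. By the norm limitation theorem, $E$ and $F(c_0^{1/p})$ have the same norm group in $F^\times$. The second equation of \eqref{E:slot} now gives $\eta\in E^\times$ with $\N_{E/F}(\eta)=b/a$.

\emph{Step 3: the pencil.} Put
\[
f(t)=\N_{E(t)/F(t)}\Bigl(\frac{1+\eta t}{1+t}\Bigr),\qquad\text{so that}\quad f(0)=1,\quad f(\infty)=b/a .
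\]
Let $C$ be the smooth projective model of $y^p=af(t)$, regarded as a curve over $k$. Its fibers over $t=0$ and $t=\infty$ are $\Spec L_1$ and $\Spec L_2$; in particular $C$ is connected. In $F'(t)$, the function $f$ is a norm from $\widetilde F(t)$, hence from $F'(c^{1/p})(t)$. Thus $(f,c)=0$, and
\[
\beta=(a,c)=(af,c)=(y^p,c)=0\quad\text{in }\Br(k(C)\otimes_kk').
\]
Lemma~\ref{L:pencil} applies.
\end{proof}

\subsection{Towers}

By a \emph{tower of length $j$} over $F$ we mean a field obtained from $F$ by $j$ successive cyclic extensions of degree $p$.

\begin{pro}\label{P:tower}
Let $F/k$ be finite. If $L_1$ and $L_2$ are disjoint and are towers of the same length over $F$, then $\Sigma(L_1)=\Sigma(L_2)$.
\end{pro}

\begin{proof}
We use induction on the length $j$, for all $F$ at once. The case $j=0$ is trivial. Let $j\geq1$, and let $K_i\subset L_i$ be the next-to-last field of the tower.

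By Lemma~\ref{L:onefield}$(ii)$, we may compose all these fields with an unramified extension of $F$ of degree prime to $p$. So we may assume that $F^\times/p$ has more than $np^{j-1}$ elements. The kernel of $F^\times/p\to K_i'^\times/p$ has at most $[K_i':F]=np^{j-1}$ elements, and is thus a proper subspace. Choose $v\in F^\times$ outside both kernels.

The fields $M_i=K_i(v^{1/p})$ are disjoint. Lemma~\ref{L:step}, applied over $K_i$, gives $\Sigma(L_i)=\Sigma(M_i)$. Both $M_i$ are towers of length $j-1$ over $F(v^{1/p})$, so $\Sigma(M_1)=\Sigma(M_2)$ by induction.
\end{proof}

Disjoint fields of degree $p^j$ over $k$ exist for every $j\geq0$. Indeed, if $F$ is disjoint then $V_0\neq V$, in the notation of the proof of Lemma~\ref{L:step}, and $F(v^{1/p})$ is disjoint for $v\notin V_0$.

\begin{pro}\label{P:generate}
For each $j\ge0$, choose a disjoint field $L^{(j)}$ of degree $p^j$ over $k$. Then, for every finite $L/k$, the set $\Sigma(L)$ lies in the subgroup of $Q$ generated by $\bigcup_j\Sigma(L^{(j)})$.
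\end{pro}

\begin{proof}
Let $\Omega/k$ be a finite Galois extension containing $L$ and the fields $L^{(j)}$ with $p^j\leq[L:k]$. Let $F$ be the fixed field of a Sylow $p$-subgroup of $\Gal(\Omega/k)$, and put $d=[F:k]$. Every field between $F$ and $\Omega$ is a tower over $F$.

Write $L\otimes_kF=\prod_iM_i$. For $x\in P(L)$ we have $d\langle x\rangle=\sum_i\langle x_{M_i}\rangle$, and the terms with $M_i$ not disjoint vanish. If $M_i$ is disjoint, it is a tower of some length $j$ over $F$, with $p^j\le[L:k]$. The field $L^{(j)}F$ is a disjoint tower of the same length. Proposition~\ref{P:tower} and Lemma~\ref{L:onefield}$(ii)$ give
\[
\Sigma(M_i)=\Sigma(L^{(j)}F)=d\cdot\Sigma(L^{(j)}).
\]
Since $d$ is invertible on $Q$, the proposition follows.
\end{proof}

\section{Points of large degree}\label{S:curve}

It remains to choose the fields $L^{(j)}$ well.

\subsection{A curve carrying the fundamental classes}

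\begin{lem}\label{L:curve}
Let $F$ be disjoint. There exist a smooth affine curve $U$ over $F$, possibly disconnected, and a class $\beta_U\in H^2(\Gamma,\OO(U)'^\times)$ with the following property. For every sufficiently large $j$, there is a closed point $x_j\in U$ whose residue field $F_j$ is disjoint and has degree $p^j$ over $F$, and at which $\beta_U$ specializes to $u_{F_j}$.
\end{lem}

\begin{proof}
Let $e$ be the ramification index of $F'/F$, and let $\pi$ be a uniformizer of $F$. Since $e$ is a power of $p$ and the residue field is perfect, there is a uniformizer $\varpi$ of $F'$ with $\varpi^e/\pi\equiv1\pmod\varpi$. Put
\[
t=z^e/\pi-1\in F[z],\qquad w=z/\varpi-1\in F'[z],\qquad \epsilon=t/w^e .
\]
Let $U_0\subset\mathbb A^1_F$ be the open set on which $t$ and $\N w$ are invertible.

For $p^j>e$, let $F_j=F(\tau)$, where $\tau$ is a root of the Eisenstein equation $\tau^{p^j}=\pi(1+\tau)$. Consider the point $z=\tau^{p^j/e}$. There $t=\tau$, so the residue field of this point is $F_j$. In each factor of $F_j'=F_j\otimes_FF'$, the element $z/\varpi$ is a unit, and
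\[
w^e\equiv(z/\varpi)^e-1\equiv\tau\pmod\varpi .
\]
As $|\varpi|<|\tau|$, our point lies in $U_0$, and $|\epsilon-1|<1$ in each factor of $F_j'$.

Let $\psi$ be the unramified character of $F$ that sends Frobenius to $1/n$. Its restriction to $F'$ has order $e$, and cuts out the unramified extension $F^\sharp/F'$ of degree $e$. Choose $\omega\in\OO_{F^\sharp}$ of trace $1$, and put
\[
q(y)=\N_{F^\sharp/F'}(1+\omega y)=1+y+\cdots\in\OO_{F'}[y].
\]
The conditions $q(y)=\epsilon$ and $dq/dy\neq0$ define an affine scheme \'etale over $U_0\otimes_FF'$. Let $U$ be its Weil restriction along $U_0\otimes_FF'\to U_0$. Then $U$ is affine and \'etale over $U_0$. By Hensel's lemma, our point lifts to a point $x_j\in U$ with residue field $F_j$.

Consider the cyclic class $(\psi,t)\in\Br(U)$. On $U\otimes_FF'$ we have $t=w^e\epsilon$, and $\epsilon$ is the norm of a unit on $U\otimes_FF^\sharp$. So $(\psi,t)$ vanishes on $U\otimes_FF'$. At $x_j$ it has invariant $1/n$, because $F_j/F$ is totally ramified and $t(x_j)$ is a uniformizer. Each factor of $F_j'$ thus splits a class of order $n$ in $\Br(F_j)$. It follows that $F_j'$ is a field, and that the class is $u_{F_j}$.

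At the generic points of $U$, the class $(\psi,t)$ comes from a $2$-cocycle of $\Gamma$. After removing finitely many closed points from $U$, this cocycle takes values in $\OO(U)'^\times$ and defines $\beta_U$. Only finitely many $x_j$ are removed.
\end{proof}

\subsection{Finiteness modulo norms}

\begin{teo}\label{T:Q}
Under the assumption \eqref{E:hyp}, the group $Q$ is finite.
\end{teo}

\begin{proof}
The group $Q$ is generated by the closed points of $X$ with disjoint residue field. By Lemma~\ref{L:lift}, it suffices to show for our fixed pair $(P,\varphi)$ that the sets $\Sigma(L)$ generate a finite group.

Choose a disjoint field $F$ of degree $n$ over $k$. By \eqref{E:points} there is a point $o\in P(F)$. Let $U$, $\beta_U$ and $x_j$ be as in Lemma~\ref{L:curve}. For each $\mu$ in the finite group $\widehat H^{-2}(\Gamma,Y)$, represent $\beta_U\cup\mu$ by an element $\theta_\mu\in T(U)$, and put $g_\mu=o\cdot\theta_\mu:U\to P$. By \eqref{E:TN} and Lemma~\ref{L:onefield}$(i)$, for large $j$ we have
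\[
\Sigma(F_j)=\bigl\{(\varphi g_\mu)_*[x_j]\ :\ \mu\in\widehat H^{-2}(\Gamma,Y)\bigr\}.
\]

Let $\overline U$ be the smooth compactification of $U$, with boundary $S$. The relative Picard group $\Pic(\overline U,S)$ is the group of divisors on $U$ modulo divisors of functions equal to $1$ on $S$. By Proposition~\ref{P:recip}, each $(\varphi g_\mu)_*$ induces a map $\Pic(\overline U,S)/p\to Q$. There is an exact sequence
\[
\bigoplus_{s\in S}k(s)^\times\to\Pic(\overline U,S)\to\Pic(\overline U)\to0 .
\]
On each component of $\overline U$, the group of divisor classes of degree zero is the kernel of a map from the rational points of the Jacobian to a finite subgroup of the Brauer group of the constant field. Mattuck's theorem therefore shows that $\Pic(\overline U,S)/p$ is finite. So the sets $\Sigma(F_j)$, for large $j$, lie in a single finite subgroup of $Q$.

The degrees $[F_j:k]=np^j$ run through all but finitely many powers of $p$. For each remaining power, choose any disjoint field of that degree; it contributes a finite set by Lemma~\ref{L:onefield}$(i)$. Since $pQ=0$, Proposition~\ref{P:generate} finishes the proof.
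\end{proof}

\section{The Albanese kernel}\label{S:proof}

\subsection{Torsors under abelian varieties}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We first show that $\CH_0(X)/p$ is finite. We use induction on the degree $n$ of a splitting field $k'/k$, for all $k$ at once. The case $n=1$ is Proposition~\ref{P:split}. Let $n>1$.

If $k_1/k$ has degree prime to $p$, the norm $\CH_0(X_{k_1})/p\to\CH_0(X)/p$ is onto. When $\Gamma$ is not a $p$-group, we take for $k_1$ the fixed field of a Sylow $p$-subgroup and apply the induction hypothesis. When $\Gamma$ is a $p$-group, we replace $k$ by an unramified extension $k_1$ of large degree prime to $p$, and $k'$ by $k'k_1$. This leaves $\Gamma$ unchanged and ensures \eqref{E:hyp}. The groups $\CH_0(X_{k''})/p$ with $k\subsetneq k''\subseteq k'$ are finite by induction, and $Q$ is finite by Theorem~\ref{T:Q}. Hence $\CH_0(X)/p$ is finite.

For a prime $\ell\neq p$, the group $\CH_0(X)/\ell$ is finite for every smooth projective variety over $k$ \cite{SS,CT11}. It follows that $\CH_0(X)/m$ is finite for all $m$. So is $A_0(X)/m$, since $A_0(X)$ is a direct summand of $\CH_0(X)$. The kernel of $F^2(X)/m\to A_0(X)/m$ is a quotient of a subgroup of $A(k)[m]$. Thus $F^2(X)/m$ is finite as well.

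Finally, let $k'/k$ be a splitting field of degree $n$, and let $\nu$ be the number of roots of unity in $k'$. By Proposition~\ref{P:split}, the subgroup
\[
D=\N_{k'/k}\bigl(\nu F^2(X_{k'})\bigr)\subseteq F^2(X)
\]
is divisible, and hence a direct summand. It contains $n\nu F^2(X)$, so it has finite index.
\end{proof}

\subsection{Somekawa $K$-groups and products of curves}

Recall that $K(k;A_1,\dots,A_r)$ is generated by symbols $\{a_1,\dots,a_r\}_{L/k}$, with $L/k$ finite and $a_i\in A_i(L)$. The relations are multilinearity, the projection formula, and Weil reciprocity on curves \cite{Som}.

\begin{proof}[Proof of Theorem~\ref{T:som}]
$(i)$ The product $A=A_1\times\dots\times A_r$ has potentially toric reduction. By the projection formula and Weil reciprocity, sending a closed point $x=(x_1,\dots,x_r)$ to $\{x_1,\dots,x_r\}_{k(x)/k}$ defines a homomorphism $\CH_0(A)\to K(k;A_1,\dots,A_r)$. It sends
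\[
\N_{L/k}\bigl(([a_1]-[0])\times\dots\times([a_r]-[0])\bigr)
\]
to $\{a_1,\dots,a_r\}_{L/k}$, and this cycle lies in $F^2(A)$ because $r\geq2$. So $K(k;A_1,\dots,A_r)$ is a quotient of $F^2(A)$. By Theorem~\ref{T:main} it has a divisible subgroup of finite index, which is a direct summand.

$(ii)$ Let $C_1,\dots,C_d$ be the curves and $J_1,\dots,J_d$ their Jacobians. Since the curves have rational points, \cite[Cor.~2.4.1]{RS} gives
\[
F^2(C_1\times\dots\times C_d)\cong\bigoplus_{r\ge2}\ \bigoplus_{i_1<\dots<i_r}K(k;J_{i_1},\dots,J_{i_r}).
\]
Apply $(i)$ to each summand.
\end{proof}

\end{document}
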